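\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm, centering]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
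\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Sum rules for measures with unbounded supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Golinskii--Ibragimov form of the strong Szeg\H{o} theorem to orthogonal polynomials on the whole real line. For every Freud weight $\mu^0$, a measure has the form $g \ud \mu^0$ with $\log g \in \dot H^{1/2}(\RR)$ if and only if the relative deviations of its Jacobi parameters from those of $\mu^0$ are square summable with weight $n$. This correspondence is a homeomorphism, and it is governed by an exact sum rule. In particular, we describe the spectral measures of all Jacobi matrices that are Hilbert--Schmidt perturbations of the Hermite matrix, which is a Killip--Simon theorem for unbounded Jacobi parameters. We also prove a sum rule for the Laguerre weights.
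\end{abstract}

\maketitle

\section{Introduction} \label{sec:1}
Denote by $\calM$ the set of Borel probability measures on $\RR$ that have infinite support and finite moments of every order. Each $\mu \in \calM$ has a unique sequence $(p_n : n \geq 0)$ of \emph{orthonormal polynomials} with $\deg p_n = n$ and positive leading coefficients. With $p_{-1} = 0$ they satisfy
\begin{equation} \label{eq:rec}
	x p_n(x) = a_{n-1} p_{n-1}(x) + b_n p_n(x) + a_n p_{n+1}(x), \quad n \geq 0,
\end{equation}
where $a_n > 0$ and $b_n \in \RR$ are the \emph{Jacobi parameters} of $\mu$. We collect them in the symmetric tridiagonal \emph{Jacobi matrix} $J$, with $J_{nn} = b_n$ and $J_{n,n+1} = a_n$. Every Jacobi matrix comes from some $\mu \in \calM$. This measure is unique, or \emph{determinate}, exactly when $J$ is essentially self-adjoint on finitely supported sequences. A finite exponential moment is sufficient for that.

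A basic problem of the theory is to match classes of measures with classes of recurrence coefficients. Exact matches usually come from \emph{sum rules}, that is, identities between a functional of the measure and a functional of the coefficients. For a measure on the unit circle with Verblunsky coefficients $(\alpha_n : n \geq 0)$, the strong Szeg\H{o} theorem in the form due to Ibragimov \cite{Ibragimov} and Golinskii--Ibragimov \cite{GI} reads
\begin{equation} \label{eq:GI}
	-\sum_{n=0}^\infty (n+1) \log \big( 1 - |\alpha_n|^2 \big) = \sum_{k=1}^\infty k |\hat\phi_k|^2.
\end{equation}
Here $\ue^{\phi}$ is the density of the measure, and the right-hand side is infinite if there is a singular part or $\phi \notin L^1$ (see \cite[Chapter 6]{Simon}). On the real line, Killip and Simon \cite{KS} used a sum rule to describe the measures whose Jacobi matrices are Hilbert--Schmidt perturbations of the free one, and Ryckman \cite{Ryckman} carried the characterization given by \eqref{eq:GI} over to an interval. For periodic and finite gap backgrounds see \cite{DKS, Yuditskii}, and for sum rules derived from large deviations see \cite{GNR}. All of this concerns \emph{bounded} Jacobi parameters. The Szeg\H{o} theorem of Bessonov and Denisov \cite{BD} does treat measures on the whole line, but it requires a finite logarithmic integral, and by Krein's theorem no determinate measure has one.

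For unbounded supports the two directions have been studied separately, each under regularity assumptions. Starting from a weight $\ue^{-V}$, one obtains asymptotics of the Jacobi parameters, as in the proof of Freud's conjecture \cite{LMS} and its refinements \cite{DKMVZ, KM, LL2001}. Starting from Jacobi parameters that satisfy conditions of bounded variation type, one obtains a continuous positive density, see, e.g. \cite{AG, ST}. A natural test case is given by the measures
\begin{equation} \label{eq:mug}
	\ud \mu = g \ud \mu^0,
\end{equation}
where $\mu^0$ is well understood. For suitable $g$ there are relative asymptotics of the polynomials \cite{Lopez}, of Hankel determinants \cite{BCW} and of Christoffel--Darboux kernels \cite{Swiderski}. However, as \'{S}widerski points out in \cite[Section 1]{Swiderski}, a general description of the Jacobi parameters of \eqref{eq:mug} has been missing.

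In this article we give such a description, in the form of a necessary and sufficient condition. Let $\calH$ be the space of measurable functions $\phi : \RR \to \RR$ such that
\begin{equation} \label{eq:H}
	\| \phi \|_\calH^2 = \frac{1}{8 \pi^2} \int_\RR \int_\RR \bigg( \frac{\phi(x) - \phi(y)}{x-y} \bigg)^2 \ud x \ud y < \infty.
\end{equation}
This is the homogeneous Sobolev space $\dot H^{1/2}(\RR)$. Our reference measures are the following.

\begin{definition} \label{def:Freud}
A function $V \in C^1(\RR)$ with $\int_\RR \ue^{-V} \ud x = 1$ is a \emph{Freud potential} if there are positive constants $x_0, A, B, C$ such that, for $|x| \geq x_0$, the function $V$ is of class $C^2$ and
\[
	x V'(x) > 0, \qquad A \leq \frac{x V''(x)}{V'(x)} \leq B, \qquad |V'(-x)| \leq C |V'(x)|.
\]
\end{definition}

Up to additive constants, this includes $|x|^\gamma$ for all $\gamma > 1$ and every non-constant polynomial that is bounded from below. Let $a_n^0, b_n^0$ be the Jacobi parameters of $\ud \mu^0 = \ue^{-V} \ud x$. Our main result, Theorem~\ref{thm:Freud}, says that for \emph{every} $\mu \in \calM$
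\begin{equation} \label{eq:main}
	\sum_{n=0}^\infty (n+1) \frac{(a_n - a_n^0)^2 + (b_n - b_n^0)^2}{(a_n^0)^2} < \infty
	\quad \Longleftrightarrow \quad
	\ud \mu = g \ud \mu^0 \text{ with } \log g \in \calH.
\end{equation}
Moreover, the correspondence is a homeomorphism, and a sum rule expresses $\| \log g \|_\calH^2$ through the Jacobi parameters. For the standard Gaussian measure we have $a_n^0 = \sqrt{n+1}$ and $b_n^0 = 0$, and the sum rule is
\begin{equation} \label{eq:Hermite}
	\sum_{n=0}^\infty \bigg[ \frac{b_n^2}{2} + (n+1) \, G \Big( \frac{a_n^2}{n+1} \Big) \bigg]
	= \frac{1}{8 \pi^2} \int_\RR \int_\RR \bigg( \frac{\log g(x) - \log g(y)}{x-y} \bigg)^2 \ud x \ud y,
\end{equation}
where $G(t) = t - 1 - \log t \geq 0$. Thus a Jacobi matrix is a Hilbert--Schmidt perturbation of the Hermite matrix if and only if its measure is $\ue^{\phi(x) - x^2/2} \ud x$ with $\phi \in \calH$. In contrast with the Killip--Simon theorem, no singular part can occur. We are not aware of an earlier characterization of this kind for determinate measures with unbounded supports.

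Section~\ref{sec:2} contains the two steps on which everything rests. Theorem~\ref{thm:finite} is the sum rule for perturbations of finitely many parameters. Theorem~\ref{thm:dense} shows, by a variational argument, that the functions $\log g$ of such perturbations are dense in $\calH$. Neither step uses asymptotics of orthogonal polynomials. In Section~\ref{sec:3} we deduce \eqref{eq:Hermite} and its analogue for the Laguerre weights. In Section~\ref{sec:4} we prove \eqref{eq:main}, and Section~\ref{sec:5} collects examples.

Several ingredients are classical. Finite perturbations are handled through Jost solutions, and the limits through semicontinuity, as in \cite{KS}. The coefficient side of our sum rule is also a known functional. Its critical point equations are Freud's equations \cite{Freud}, whose positivity properties were exploited by Magnus \cite{Magnus}, and it is the exponent in the tridiagonal models of $\beta$-ensembles \cite{DE, KRV}. A finite trace identity that bounds squared deviations of Jacobi parameters appears in recent work on edge universality \cite[Section 8.2.4]{Kwak}. What we add is the identification of this functional with \eqref{eq:H}, for all measures.

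\section{Properties of finite perturbations} \label{sec:2}

Throughout this section $V$ is \emph{admissible}. By this we mean that $V \in C^1(\RR)$, that $V'$ grows at most polynomially, that $\liminf_{|x| \to \infty} V(x)/|x| > 0$, and that $w^0 = \ue^{-V}$ has integral one. Freud potentials are admissible. Objects associated with $\ud \mu^0 = w^0 \ud x$ carry the superscript $0$.

Let $\calS$ be the set of probability measures $\ud \mu = \ue^{\phi_\mu} \ud \mu^0$ with $\phi_\mu \in \calH$. For $\mu \in \calM$ we put
\[
	\calI(\mu) =
	\begin{cases}
		\| \phi_\mu \|_\calH^2 & \text{if } \mu \in \calS, \\
		\infty & \text{otherwise.}
	\end{cases}
\]

\subsection{The space $\calH$} \label{sec:2.1}
The Cayley transform maps $\ud \tau = \ud x / (\pi (1+x^2))$ to the normalized arc length on the unit circle, and it turns $\| \phi \|_\calH^2$ into the right-hand side of \eqref{eq:GI}. Hence $\calH / \RR$ is a Hilbert space, and $\{ \phi \in \calH : \int \phi \ud \tau = 0 \}$ embeds compactly in $L^2(\tau)$. Weak convergence in $\calH/\RR$ is denoted by $\rightharpoonup$. The set $C_c^\infty(\RR)$ is dense in $\calH/\RR$. Indeed, if $\phi$ is orthogonal to it, then $\sum_k |k| \hat\phi_k \ue^{ik\theta}$ is a distribution of class $H^{-1/2}$ supported at one point of the circle, so it vanishes. Finally, the Lebedev--Milin inequality (see, e.g. \cite[Section 5.1]{Duren}) states that
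\begin{equation} \label{eq:LM}
	\log \int_\RR \ue^{\phi} \ud \tau \leq \int_\RR \phi \ud \tau + \| \phi \|_\calH^2, \quad \phi \in \calH.
\end{equation}

\begin{lemma} \label{lem:comp}
The map $\mu \mapsto \phi_\mu$ is a bijection of $\calS$ onto $\calH/\RR$, and every $\mu \in \calS$ has a finite exponential moment. Moreover, for any sequence $(\mu_k : k \geq 1)$ in $\calS$ the following hold.
\begin{enumerate}
\item[(i)] If $\phi_{\mu_k} \rightharpoonup \phi_\mu$, then $\int f \ud \mu_k \to \int f \ud \mu$ for each measurable $f$ of polynomial growth. In particular, every Jacobi parameter of $\mu_k$ converges to that of $\mu$.
\item[(ii)] If $\sup_k \calI(\mu_k) < \infty$ and the Jacobi parameters of $\mu_k$ converge to those of some $\mu \in \calM$, then $\mu \in \calS$ and $\phi_{\mu_k} \rightharpoonup \phi_\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
The only property of $\mu^0$ that we need is
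\begin{equation} \label{eq:Lp}
	\ue^{\epsilon |x|} \frac{\ud \mu^0}{\ud \tau} \in L^p(\tau) \quad \text{for some } \epsilon > 0 \text{ and } p > 1.
\end{equation}
If $\psi \in \calH$, then by \eqref{eq:LM} the function $\ue^\psi$ lies in $L^q(\tau)$ for all $q < \infty$. So $\int \ue^{\epsilon |x| + \psi} \ud \mu^0 < \infty$, which gives the first two assertions.

In (i), let $\psi_k$ and $\psi$ be the representatives of $\phi_{\mu_k}$ and $\phi_\mu$ with $\tau$-mean zero. Then $\psi_k \to \psi$ in $L^2(\tau)$, and by \eqref{eq:LM} the sequence $(\ue^{\psi_k})$ is bounded in every $L^q(\tau)$. By Vitali's theorem it converges to $\ue^\psi$ in every $L^q(\tau)$. It remains to use \eqref{eq:Lp} and to normalize.

In (ii), each weak limit point of $(\phi_{\mu_k})$ is of the form $\phi_\nu$ with $\nu \in \calS$. By (i), the measures $\nu$ and $\mu$ have the same Jacobi parameters. As $\nu$ is determinate, $\nu = \mu$.
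\end{proof}

\subsection{The sum rule for finite perturbations} \label{sec:2.2}
For $N \geq 1$ let $\calF_N$ be the set of Jacobi matrices with $a_n = a_n^0$ and $b_n = b_n^0$ for all $n \geq N$. It is an open convex subset of an affine space of dimension $2N$. Put $\calF = \bigcup_N \calF_N$. Every $J \in \calF$ is a bounded perturbation of $J^0$, so it is essentially self-adjoint. We write $\mu_J$ for its measure, and $(e_n : n \geq 0)$ for the standard basis of $\ell^2$.

Let $D$ be a real symmetric tridiagonal matrix with finitely many non-zero entries. Using the orthonormal polynomials of $\mu_J$, define
\[
	Q_{J,D} = \sum_{j,k} D_{jk} p_j p_k, \quad \text{so that} \quad \tr \big( f(J) D \big) = \int_\RR f Q_{J,D} \ud \mu_J.
\]
Orthogonality gives $\int (p_n^2)' \ud \mu_J = 0$ and $\int (p_n p_{n+1})' \ud \mu_J = (n+1)/a_n$. Therefore,
\begin{equation} \label{eq:Qprime}
	\int_\RR Q_{J,D}' \ud \mu_J = 2 \sum_{n} (n+1) \frac{D_{n,n+1}}{a_n}.
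\end{equation}

\begin{proposition} \label{prop:der}
If $J \in \calF_N$, then $\ud \mu_J = \ue^{\phi_J} \ud \mu^0$ with $\phi_J \in \RR + W^{1,2}(\RR) \subset \calH$. The map $\calF_N \ni J \mapsto \phi_J \in \calH/\RR$ is smooth, and its derivative in a direction $D$ satisfies
\begin{align}
	\label{eq:d1}
	2 \partial_D \langle \psi, \phi_J \rangle_\calH &= \int_\RR \psi' Q_{J,D} \ud \mu_J, \quad \psi \in W^{1,2}(\RR), \\
	\label{eq:d2}
	\partial_D \| \phi_J \|_\calH^2 &= \int_\RR \big( V' Q_{J,D} - Q_{J,D}' \big) \ud \mu_J.
\end{align}
\end{proposition}
\begin{proof}
Let $\calA$ consist of the functions $F$ such that $F$ and $F'$ belong to the Hardy space $H^2(\CC_+)$. It is a Banach algebra, and its elements are continuous on $\overline{\CC_+}$ and vanish at infinity. For real $f \in W^{1,2}(\RR)$ the Cauchy transform $C[f](z) = \int f(x) (x-z)^{-1} \ud x$ lies in $\calA$, and $\Im C[f] = \pi f$ on $\RR$. For $\psi \in W^{1,2}(\RR)$ we have $\| \psi \|_\calH^2 = (8 \pi^2)^{-1} \int |t| |\hat\psi(t)|^2 \ud t$, where $\hat\psi(t) = \int \psi(x) \ue^{-itx} \ud x$. Thus Plancherel's theorem gives
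\begin{equation} \label{eq:pair}
	\langle \psi, \Re F \rangle_\calH = -\frac{1}{4 \pi} \int_\RR \psi' \Im F \ud x, \quad F \in \calA.
\end{equation}

For $z \in \CC_+$ let $R_{jk}(z) = \int p_j p_k (x-z)^{-1} \ud \mu_J$ be the entries of $R = (J-z)^{-1}$. The polynomial $(p_j(x) - p_j(z))/(x-z)$ has degree $j-1$ in $x$. Hence
\begin{equation} \label{eq:res}
	p_j(z) R_{k0} = R_{jk} \quad (j \leq k), \qquad p_{k+1}(z) R_{k0} = R_{k+1,k} - \frac{1}{a_k}.
\end{equation}
In particular, $R_{N0} = R_{NN}/p_N$ has no zeros in $\CC_+$, and $R_{N0}(iy) \sim -a_0 \cdots a_{N-1} (iy)^{-N-1}$ as $y \to \infty$.

We first compute $\mu_J$. For $z \in \overline{\CC_+}$ put $u_n = R_{n0}^0 = C[p_n^0 w^0]$ when $n \geq N$. Define $u_{N-1}, \ldots, u_0$ and then $L$ by solving the equations
\[
	(J - z) u(z) = L(z) e_0
\]
backwards, starting from the row $N$. The later rows hold automatically. For $z \in \CC_+$ we have $u \in \ell^2$, so $u = L R e_0$. Consequently,
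\begin{equation} \label{eq:L}
	L = \frac{R_{N0}^0}{R_{N0}} \neq 0 \text{ on } \CC_+, \qquad \lim_{y \to \infty} L(iy) = \ell := \prod_{n<N} \frac{a_n^0}{a_n}.
\end{equation}
For real $z = x$ the Wronskian $a_n \Im (u_n \overline{u_{n+1}})$ does not depend on $n \geq 0$. At $n = 0$ it equals $\Im (u_0 \overline{L})$. At $n = N$ it has the same value as for $J^0$, namely $\Im R_{00}^0(x) = \pi w^0(x) > 0$. So $L$ has no real zeros, and $R_{00} = u_0/L$ is continuous up to $\RR$, where its imaginary part is $\pi w^0 / |L|^2$. By Stieltjes inversion, $\ud \mu_J = w \ud x$ with $w = w^0/|L|^2$.

By construction $L = P_1 u_N + P_2 u_{N+1}$, where $P_1, P_2$ are real polynomials of bounded degrees whose coefficients are smooth functions of $J$. Put $q = P_1 p_N^0 + P_2 p_{N+1}^0$. Then $L - C[q w^0]$ is a polynomial, and \eqref{eq:L} identifies it:
\begin{equation} \label{eq:Lq}
	L = \ell + C[q w^0].
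\end{equation}
Thus $E = L/\ell \in 1 + \calA$ depends smoothly on $J$, and $|E|$ is bounded from below on $\overline{\CC_+}$. It follows that $1/E \in 1 + \calA$ and $F_J = \log E \in \calA$. The map $J \mapsto F_J$ is smooth, because $\log(E+H) - \log E$ is a convergent power series in $H/E$ for small $H \in \calA$. Since $\phi_J = -2 \Re F_J - 2 \log \ell$, this proves the first two assertions.

Next, $\partial_D R = -RDR$, and $D_{jk} = 0$ unless $j,k \leq N$. By \eqref{eq:L} and \eqref{eq:res},
\[
	\frac{\partial_D L}{L} = \frac{(RDR)_{N0}}{R_{N0}} = \sum_{j,k} D_{jk} p_j(z) R_{k0} = \tr (RD) - \sum_k \frac{D_{k,k+1}}{a_k} = \tr(RD) + \frac{\partial_D \ell}{\ell}.
\]
So $\partial_D F_J = \tr(RD) = C[Q_{J,D} w]$, and \eqref{eq:d1} follows from \eqref{eq:pair}. Finally, apply \eqref{eq:d1} to $\psi = -2 \Re F_J$. As $\psi' w = w' + V' w$, an integration by parts gives \eqref{eq:d2}.
\end{proof}

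We write $J_M$ for the upper left $M \times M$ corner of $J$.

\begin{theorem} \label{thm:finite}
For every $J \in \calF$ the limit in
\begin{equation} \label{eq:E}
	\calE(J) = \lim_{M \to \infty} \big[ \tr V(J_M) - \tr V(J_M^0) \big] - 2 \sum_{n} (n+1) \log \frac{a_n}{a_n^0}
\end{equation}
exists, and $\calE(J) = \| \phi_J \|_\calH^2$. Moreover,
\begin{equation} \label{eq:EB}
	\calE(J) = \lim_{M \to \infty} \calB(J_M, J_M^0) + 2 \sum_n (n+1) \, G \Big( \frac{a_n}{a_n^0} \Big),
\end{equation}
where $\calB(X,Y) = \tr [ V(X) - V(Y) - V'(Y)(X-Y) ]$.
\end{theorem}
\begin{proof}
Let $D = J - J^0$ and $J^s = J^0 + sD$. For large $M$ we regard $D$ as an $M \times M$ matrix, and
\[
	\tr V(J_M) - \tr V(J_M^0) = \int_0^1 \tr \big( V'(J_M^s) D \big) \ud s.
\]
The integrand is the $M$-point Gauss quadrature of $V' Q_{J^s,D}$ with respect to $\mu_{J^s}$. This measure is determinate, and $V'$ is continuous and of polynomial growth. So the quadratures converge to the integral. They are bounded uniformly in $s$ and large $M$, by comparison with a polynomial majorant of the integrand. Hence the limit in \eqref{eq:E} equals $\int_0^1 \int V' Q_{J^s,D} \ud \mu_{J^s} \ud s$. Integrating \eqref{eq:d2} over $s \in [0,1]$ and using \eqref{eq:Qprime}, we get $\calE(J) = \| \phi_J \|_\calH^2$. The formula \eqref{eq:EB} follows from \eqref{eq:Qprime} and
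\[
	\lim_{M \to \infty} \tr \big( V'(J_M^0) D \big) = \int_\RR V' Q_{J^0,D} \ud \mu^0 = \int_\RR Q_{J^0,D}' \ud \mu^0. \qedhere
\]
\end{proof}

Given any $\mu \in \calM$ with Jacobi matrix $J$, let $J^{[N]} \in \calF_N$ be the matrix that keeps the parameters $a_n, b_n$ of $J$ for $n < N$. Theorem~\ref{thm:finite} and Lemma~\ref{lem:comp}(ii), applied along a subsequence, imply
\begin{equation} \label{eq:lsc}
	\calI(\mu) \leq \liminf_{N \to \infty} \calE(J^{[N]}).
\end{equation}

\subsection{Approximation by finite perturbations} \label{sec:2.3}
To reverse \eqref{eq:lsc} we have to approximate a given $\psi \in \calH$ by functions $\phi_J$. We know nothing yet about the Jacobi parameters associated with $\psi$, so we cannot truncate them. We use best approximations instead.

\begin{theorem} \label{thm:dense}
The set $\{ \phi_J : J \in \calF \}$ is dense in $\calH/\RR$ in the norm topology.
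\end{theorem}
\begin{proof}
It suffices to approximate $\psi \in C_c^\infty(\RR)$. For $s \in [0,1]$ and $N \geq 1$ let
\[
	m_N(s) = \inf_{J \in \calF_N} \big( \| \phi_J \|_\calH^2 - 2 s \langle \psi, \phi_J \rangle_\calH \big).
\]
Testing with $J^0$ shows that $m_N(s) \leq 0$, so only the matrices with $\| \phi_J \|_\calH \leq 2 \| \psi \|_\calH$ matter. By Lemma~\ref{lem:comp}(i), the corresponding functions $\phi_J$ form a weakly compact set. Hence the infimum is attained. Let $\mu_{N,s}$ be the measure of a minimizer, and let $\phi_{N,s} = \phi_{\mu_{N,s}}$.

The polynomials $p_n^2$ and $p_n p_{n+1}$ with $n < N$ have degrees $0, 1, \ldots, 2N-1$. Therefore every real polynomial of degree less than $2N$ is of the form $Q_{J,D}$. Since $\calF_N$ is open, \eqref{eq:d1} and \eqref{eq:d2} give
\begin{equation} \label{eq:EL}
	\int_\RR \big( (V' - s \psi') Q - Q' \big) \ud \mu_{N,s} = 0, \quad \deg Q < 2N.
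\end{equation}
Fix $s$, and let $\phi_\mu$ be a weak limit point of the bounded sequence $(\phi_{N,s} : N \geq 1)$. By Lemma~\ref{lem:comp}(i), the measure $\ud \mu = w \ud x$ satisfies \eqref{eq:EL} for all polynomials. It has an exponential moment, so the function
\[
	\zeta \mapsto \int_\RR \big( V'(x) - s \psi'(x) - i \zeta \big) \ue^{i \zeta x} \ud \mu(x)
\]
is analytic in a strip around $\RR$. All its derivatives at $0$ vanish, and so it is identically zero. This means that $w' + (V' - s \psi') w = 0$ in the sense of distributions. Hence $w$ is a constant multiple of $\ue^{s \psi - V}$. We have shown that
\begin{equation} \label{eq:weak}
	\phi_{N,s} \rightharpoonup s \psi \quad \text{as } N \to \infty, \quad s \in [0,1].
\end{equation}

The parameter $s$ lets us pass to convergence in norm. Fix $k \geq 1$. A minimizer for $s = j/k$ is a competitor for $s = (j+1)/k$, so
\[
	m_N \Big( \frac{j+1}{k} \Big) \leq m_N \Big( \frac{j}{k} \Big) - \frac{2}{k} \langle \psi, \phi_{N,j/k} \rangle_\calH, \quad 0 \leq j < k.
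\]
We sum over $j$ and use $m_N(0) = 0$ and \eqref{eq:weak}. This yields $\limsup_N m_N(1) \leq -(1 - 1/k) \| \psi \|_\calH^2$. As $k$ is arbitrary,
\[
	\| \phi_{N,1} - \psi \|_\calH^2 = m_N(1) + \| \psi \|_\calH^2 \to 0. \qedhere
\]
\end{proof}

\section{Sum rules for the classical weights} \label{sec:3}

\subsection{The Hermite weight} \label{sec:3.1}
For a quadratic potential the functional \eqref{eq:E} is a series of non-negative terms, and no further estimates are needed.

\begin{theorem} \label{thm:Hermite}
Let $\mu^0$ be the standard Gaussian measure. For every $\mu \in \calM$,
\begin{equation} \label{eq:Hermite2}
	\sum_{n=0}^\infty \bigg[ \frac{b_n^2}{2} + (n+1) \, G \Big( \frac{a_n^2}{n+1} \Big) \bigg] = \calI(\mu),
\end{equation}
where both sides may be infinite. In particular,
\[
	\sum_{n=0}^\infty \Big[ \big( a_n - \sqrt{n+1} \big)^2 + b_n^2 \Big] < \infty
\]
if and only if $\ud \mu = \ue^{\phi(x) - x^2/2} \ud x$ for some $\phi \in \calH$.
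\end{theorem}
\begin{proof}
Let $\Sigma(J)$ be the left-hand side of \eqref{eq:Hermite2}. For $J \in \calF$ the limit in \eqref{eq:E} equals $\sum_n (b_n^2/2 + a_n^2 - n - 1)$, so $\calE(J) = \Sigma(J)$. For general $J$, the numbers $\calE(J^{[N]})$ are the partial sums of $\Sigma(J)$, and \eqref{eq:lsc} gives $\calI(\mu) \leq \Sigma(J)$.

Conversely, let $\mu \in \calS$. By Theorem~\ref{thm:dense} there are $J^{(k)} \in \calF$ with $\| \phi_{J^{(k)}} - \phi_\mu \|_\calH \to 0$. By Lemma~\ref{lem:comp}(i) they converge to $J$ entrywise. Fatou's lemma and Theorem~\ref{thm:finite} give
\[
	\Sigma(J) \leq \liminf_{k \to \infty} \Sigma(J^{(k)}) = \lim_{k \to \infty} \| \phi_{J^{(k)}} \|_\calH^2 = \calI(\mu).
\]
For the last assertion, convergence of either series forces $a_n/\sqrt{n+1} \to 1$, and $G(t^2) \sim 2 (t-1)^2$ as $t \to 1$.
\end{proof}

\subsection{The Laguerre weights} \label{sec:3.2}
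If $\nu \in \calM$ is supported in $[0,\infty)$, then its Jacobi parameters can be written uniquely as
\begin{equation} \label{eq:z}
	b_n = z_{2n-1} + z_{2n}, \qquad a_n^2 = z_{2n} z_{2n+1},
\end{equation}
with $z_{-1} = 0$ and $z_n > 0$ for $n \geq 0$. The numbers $z_n$ are the coefficients of the Stieltjes continued fraction of $\nu$, or the rates of the associated birth and death process. For $\alpha > -1$ the Laguerre measure $\ud \nu^0 = \Gamma(\alpha+1)^{-1} x^\alpha \ue^{-x} \ud x$ has $z_{2n}^0 = n + 1 + \alpha$ and $z_{2n+1}^0 = n+1$.

\begin{theorem} \label{thm:Laguerre}
Let $\nu \in \calM$ be supported in $[0,\infty)$. Then
\[
	\sum_{n=0}^\infty z_n^0 \, G \Big( \frac{z_n}{z_n^0} \Big)
	= \frac{1}{16 \pi^2} \int_0^\infty \!\! \int_0^\infty \bigg( \frac{\log g(x) - \log g(y)}{x-y} \bigg)^2 \frac{x+y}{\sqrt{xy}} \ud x \ud y
\]
if $\ud \nu = g \ud \nu^0$ with $g > 0$ almost everywhere. Otherwise the series diverges.
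\end{theorem}
\begin{proof}
Let $\mu$ and $\mu^0$ be the symmetric measures that are mapped to $\nu$ and $\nu^0$ by $x \mapsto x^2/2$. From now on $a_n, b_n$ are the parameters of $\mu$. Then $b_n = 0$, and by iterating \eqref{eq:rec} and comparing with \eqref{eq:z} we get $a_n^2 = 2 z_n$. Put $t = 2\alpha + 1 > -1$. The density of $\mu^0$ is $w^0 = c |x|^t \ue^{-x^2/2}$, and $(a_n^0)^2$ equals $n+1+t$ for even $n$ and $n+1$ for odd $n$. After a change of variables the claim becomes
\begin{equation} \label{eq:sym}
	\sum_{n=0}^\infty (a_n^0)^2 \, G \big( a_n^2 / (a_n^0)^2 \big) = \calI(\mu).
\end{equation}
We go through Section~\ref{sec:2} again, allowing only matrices with zero diagonal and even functions in $\calH$. Fix $p \in (1,2]$ with $tp > -1$. Then \eqref{eq:Lp} holds, and hence so does Lemma~\ref{lem:comp}.

In Proposition~\ref{prop:der} we replace $W^{1,2}$ and $H^2$ by $W^{1,p}$ and $H^p$. The space $\calA$ is still a Banach algebra, and $C$ maps $W^{1,p}$ into it by the M.~Riesz theorem. Moreover, $W^{1,p}$ embeds continuously in $\calH \cap L^{p/(p-1)}$, so \eqref{eq:pair} extends by density. The functions $u_n$ are continuous on $\overline{\CC_+} \setminus \{0\}$, and the Wronskian argument applies for $x \neq 0$. The polynomial $q$ in \eqref{eq:Lq} is obtained by running the backward recurrence from $p_N^0, p_{N+1}^0$. As the diagonal vanishes, $q$ is odd. Thus $q w^0 \in W^{1,p}$ and $L \in \ell + \calA$.

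To see that $L(0) \neq 0$, we may assume that $N$ is odd. For odd $n$ the limits $c_n = \lim_{y \downarrow 0} R_{n0}(iy) = \int x^{-1} p_n \ud \mu_J$ are finite. By \eqref{eq:rec} they satisfy $a_0 c_1 = 1$ and $a_n c_n + a_{n+1} c_{n+2} = 0$, so none of them is zero. By \eqref{eq:L}, $L(0) = c_N^0/c_N \neq 0$. Also $u_0(iy) = o(1/y)$ as $y \downarrow 0$, because $\mu^0(\{0\}) = 0$. Hence $\mu_J(\{0\}) = 0$. The rest of the proof is unchanged, since $Q_{J,D}$ is odd and so $Q_{J,D} w \in W^{1,1} \cap W^{1,p}$. We obtain \eqref{eq:d1} and \eqref{eq:d2} with $V'(x) = x - t/x$.

The integral $\int x^{-1} p_n p_{n+1} \ud \mu_J$ equals $1/a_n$ for even $n$ and $0$ for odd $n$. Together with \eqref{eq:Qprime} this gives
\[
	\partial_D \| \phi_J \|_\calH^2 = 2 \sum_n D_{n,n+1} \bigg( a_n - \frac{(a_n^0)^2}{a_n} \bigg).
\]
Integrating, we get \eqref{eq:sym} for finite perturbations.

In Theorem~\ref{thm:dense} we take an even $\psi \in C_c^\infty(\RR)$. Now \eqref{eq:EL} holds for odd $Q$. Writing $Q = xP$, we see that a limit measure $w \ud x$ satisfies
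\[
	\int_\RR \big( (x^2 - s x \psi' - t - 1) P - x P' \big) w \ud x = 0
\]
for all even polynomials $P$. By symmetry the same holds for odd $P$. As before, this implies $(xw)' + (x^2 - s x \psi' - t - 1) w = 0$. Since $w$ is even, it is a constant multiple of $\ue^{s \psi} w^0$. So \eqref{eq:weak} holds, and finite perturbations are dense among the even elements of $\calH/\RR$. Now \eqref{eq:sym} follows from \eqref{eq:lsc} and Fatou's lemma, exactly as in Theorem~\ref{thm:Hermite}.
\end{proof}

\section{Sum rules for Freud weights} \label{sec:4}

For a general potential the functional $\calE$ is not a sum of local terms, and we have to compare it with the series in \eqref{eq:main}. In Sections~\ref{sec:4.1} and~\ref{sec:4.2} we assume that $V$ is a Freud potential such that
\begin{equation} \label{eq:convex}
	V \in C^2(\RR) \quad \text{and} \quad V'' > 0.
\end{equation}
This restriction is removed in Section~\ref{sec:4.3}. The constants implicit in $\lesssim$ and $\asymp$ depend only on $V$ and on the parameter $\rho$ below, unless stated otherwise.

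\subsection{Estimates for the reference measure} \label{sec:4.1}
We may assume that $x_0 \geq 1$ and $A \leq 1 \leq B$ in Definition~\ref{def:Freud}. Let $h(x) = V'(\bar x)/\bar x$, where $\bar x = \max(|x|, x_0)$. Then
\begin{equation} \label{eq:h}
	\Big( \frac{u}{r} \Big)^{B-1} \leq \frac{h(u)}{h(r)} \leq \Big( \frac{r}{u} \Big)^{1-A}, \quad 0 < u \leq r.
\end{equation}
Moreover, $V'' \asymp h$ and $|V'(x)| \lesssim (1+|x|) h(x)$ on $\RR$. Writing $r = \max(|x|,|y|)$, we also have
\begin{equation} \label{eq:k}
	\frac{V'(x) - V'(y)}{x-y} \asymp \frac{V(x) - V(y) - V'(y)(x-y)}{(x-y)^2} \asymp h(r).
\end{equation}
Indeed, the two quotients are the integrals of $V''(y + s(x-y))$ over $s \in [0,1]$ with the weights $1$ and $1-s$. For $\eta \leq 1/2$ the set of $s \in [0,1]$ with $|y + s(x-y)| \leq \eta r$ has measure at most $4 \eta$. Both bounds now follow from \eqref{eq:h}, because $1 - A < 1$.

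Define $r_n > 0$ by $r_n^2 h(r_n) = n+1$, and put $q_n = r_n h(r_n) = (n+1)/r_n$. By \eqref{eq:h}, both sequences increase to infinity, and $r_{n+1} \leq 2 r_n$. For a symmetric tridiagonal matrix $D$ let
\[
	\| D \|_*^2 = \sum_{n=0}^\infty h(r_n) \| D e_n \|^2.
\]
By an \emph{$n$-vector} we mean a real vector supported in $\{n-1, n, n+1\}$. The spectral measure of a self-adjoint $X$ with respect to a vector $v$ is denoted by $\sigma_v^X$. Its total mass is $\|v\|^2$.

\begin{lemma} \label{lem:size}
We have $a_n^0 \asymp r_n$ and $|b_n^0| \lesssim r_n$. Moreover, let $J \in \calF$ satisfy $\| J - J^0 \|_* \leq \rho$, and let $X$ be either $J$ or $J_M$ with $M \geq n+3$. Then for every $n$-vector $v$ and every $j \geq 0$
\begin{equation} \label{eq:mom}
	\int_\RR |x|^j \ud \sigma_v^X \lesssim r_n^j \| v \|^2, \qquad \int_\RR (1+x^2) \ud \sigma_v^X \gtrsim r_n^2 \| v \|^2,
\end{equation}
where the first constant depends also on $j$.
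\end{lemma}
\begin{proof}
Write $p_n = p_n^0$. Integration by parts gives $\int x V' p_n^2 \ud \mu^0 = 2n+1$, and hence $\int x^2 h p_n^2 \ud \mu^0 \lesssim n+1$. By \eqref{eq:h} we have $|x| \leq r_n + x^2 h(x)/q_n$. Thus $\int |x| p_n^2 \ud \mu^0 \lesssim r_n$, which implies $a_n^0 + |b_n^0| \lesssim r_n$.

Next, $\| (J - J^0) e_n \| \leq \rho r_n / \sqrt{n+1}$. So the entries in the row $n$ of $X$ are $O(r_n)$. As $X$ is tridiagonal, $\| X^j v \| \lesssim r_n^j \|v\|$ for integer $j$. With H\"older's inequality this proves the first bound in \eqref{eq:mom}. Since $|V'(x)| \lesssim q_n (1 + |x|/r_n)^B$, that bound gives
\[
	\frac{n+1}{a_n^0} = \int_\RR V' p_n p_{n+1} \ud \mu^0 \lesssim q_n,
\]
that is, $a_n^0 \gtrsim r_n$.

It follows that $a_n \gtrsim r_n$ for $n \geq n_0(\rho)$. The coordinates $n, n+1, n+2$ of $Xv$ are obtained from $v_{n-1}, v_n, v_{n+1}$ by a triangular matrix with diagonal $a_{n-1}, a_n, a_{n+1}$ and entries $O(r_n)$. Hence $\| Xv \| \gtrsim r_n \|v\|$ for $n > n_0(\rho)$. For the remaining $n$ the second bound in \eqref{eq:mom} is trivial.
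\end{proof}

The next lemma says that $(p_n^0)^2 \ud \mu^0$ does not concentrate near the origin. For even potentials it follows from the pointwise bounds of Levin and Lubinsky \cite{LL1992}. We give a short proof in our generality. It combines an identity of the type used by Mhaskar \cite{Mhaskar} with the loop equation of random matrix theory (see, e.g. \cite{Johansson}).

\begin{lemma} \label{lem:origin}
For all $n \geq 0$ and $T \geq 1$,
\[
	\int_{-T}^T (p_n^0)^2 \ud \mu^0 \lesssim \frac{T}{r_n}.
\]
\end{lemma}
\begin{proof}
We drop the superscript $0$. We may assume that $n$ is large and that $T \leq \epsilon r_n$, where $\epsilon \in (0,1)$ will be fixed below. Let $K_n(x,y) = \sum_{j<n} p_j(x) p_j(y)$ and
\[
	v_x(y) = (x-y) K_n(x,y) = a_{n-1} \big( p_n(x) p_{n-1}(y) - p_{n-1}(x) p_n(y) \big).
\]
The polynomial $y \mapsto (y-x) \partial_y K_n(x,y)$ has degree less than $n$ and vanishes at $x$. So integration by parts and the reproducing property give $\int V'(y) (y-x) K_n^2(x,y) \ud \mu(y) = K_n(x,x)$. Therefore,
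\begin{equation} \label{eq:Mh}
	\int_\RR \frac{V'(x) - V'(y)}{x-y} v_x^2(y) \ud \mu(y) = K_n(x,x) + a_{n-1} V'(x) p_n(x) p_{n-1}(x).
\end{equation}
The measure $v_x^2 \ud \mu$ is the spectral measure of an $n$-vector. By \eqref{eq:mom} and the Paley--Zygmund and Chebyshev inequalities, a fixed proportion of its mass lies in a set $\{ c r_n \leq |y| \leq r_n/c \}$. In view of \eqref{eq:k}, for $|x| \leq r_n$ the left-hand side of \eqref{eq:Mh} is at least a constant multiple of
\[
	h(r_n) a_{n-1}^2 \big( p_n^2(x) + p_{n-1}^2(x) \big) \asymp n \big( p_n^2(x) + p_{n-1}^2(x) \big).
\]
If $|x| \leq \epsilon r_n$ and $\epsilon r_n \geq 1$, then $a_{n-1} |V'(x)| \lesssim \epsilon^A n$ by \eqref{eq:h}. We fix $\epsilon$ so small that the last term of \eqref{eq:Mh} can be absorbed. Then
\begin{equation} \label{eq:pK}
	p_n^2(x) \lesssim \frac{1}{n} K_n(x,x), \quad |x| \leq \epsilon r_n.
\end{equation}

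It remains to estimate $\ud \omega = K_n(x,x) \ud \mu(x)$. Put $f(x) = (iT - x)^{-1}$, $W = \int f \ud \omega$ and $S = \int h \ud \omega$. Let $(x_1, \ldots, x_n)$ be a random vector with density proportional to $\prod_{j<k} (x_j - x_k)^2 \prod_j \ue^{-V(x_j)}$, and let $\Xi = \sum_j f(x_j)$. The points $x_j$ form a determinantal process with kernel $K_n$. Hence $\EE [\Xi] = W$ and
\[
	\EE \big[ |\Xi - W|^2 \big] \leq \int_\RR |f|^2 \ud \omega = -\frac{\Im W}{T} \leq \frac{|W|}{T}.
\]
Integrating by parts in each variable, we get
\[
	\int_\RR V' f \ud \omega = \EE \bigg[ \sum_j f'(x_j) + \sum_{j \neq k} \frac{f(x_j) - f(x_k)}{x_j - x_k} \bigg] = \EE [\Xi^2].
\]
Since $|V' f| \lesssim h$, it follows that $|W|^2 \lesssim |W| + S$. Thus, for every $T \geq 1$,
\begin{equation} \label{eq:omega}
	\omega([-T,T]) \leq 2 T^2 \int_\RR |f|^2 \ud \omega \leq 2 T |W| \lesssim T \big( 1 + \sqrt{S} \big).
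\end{equation}
We use this to bound $S$. Summing \eqref{eq:omega} over dyadic $T$ with the help of \eqref{eq:h}, we see that $\{ |x| \leq r_n \}$ contributes $O(q_n (1 + \sqrt{S}))$ to $S$. By \eqref{eq:h} and \eqref{eq:mom}, the complement contributes $O(n h(r_n)) = O(q_n^2)$. Hence $1 + \sqrt{S} \lesssim q_n$, and \eqref{eq:omega} becomes $\omega([-T,T]) \lesssim T n / r_n$. Together with \eqref{eq:pK} this proves the lemma.
\end{proof}

\subsection{Convexity of the coefficient side} \label{sec:4.2}

\begin{proposition} \label{prop:convex}
Let $J, \tilde J \in \calF$ satisfy $\| J - J^0 \|_* \leq \rho$ and $\| \tilde J - J^0 \|_* \leq \rho$. Then
\begin{gather}
	\label{eq:lower}
	\frac{\calE(J) + \calE(\tilde J)}{2} - \calE \Big( \frac{J + \tilde J}{2} \Big) \gtrsim \| J - \tilde J \|_*^2, \\
	\label{eq:upper}
	\lim_{M \to \infty} \calB(J_M, J_M^0) \lesssim \| J - J^0 \|_*^2.
\end{gather}
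\end{proposition}
\begin{proof}
Let $X$ and $Y$ be the $M \times M$ corners of two matrices from the given ball, with $M$ large, and let $D = X - Y$. Choose real orthonormal bases with $X \xi_i = x_i \xi_i$ and $Y \eta_j = y_j \eta_j$. To a real $M \times M$ matrix $Z$ we assign the measure
\[
	\Pi_Z = \sum_{i,j} \langle \xi_i, Z \eta_j \rangle^2 \delta_{(x_i, y_j)}
\]
on $\RR^2$. Its marginals are $\sum_n \sigma^X_{Z e_n}$ and $\sum_n \sigma^Y_{Z^t e_n}$. Expanding the trace in the two bases gives Klein's formula
\begin{equation} \label{eq:Klein}
	\calB(X,Y) = \sum_{i,j} \big( V(x_i) - V(y_j) - V'(y_j)(x_i - y_j) \big) \langle \xi_i, \eta_j \rangle^2.
\end{equation}
Since $\langle \xi_i, D \eta_j \rangle = (x_i - y_j) \langle \xi_i, \eta_j \rangle$, the estimate \eqref{eq:k} implies
\begin{equation} \label{eq:BPi}
	\calB(X,Y) \asymp \int h(r) \ud \Pi_D, \quad \text{where} \quad r = \max(|x|,|y|).
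\end{equation}

We prove the lower bound by duality. Fix an integer $\kappa \geq B$. Let $\Lambda$ be the diagonal matrix with entries $\lambda_n = h(r_n) r_n^{-2\kappa}$, and put $Z = (1 + X^2)^\kappa D \Lambda$. The column $D e_n$ is an $n$-vector. By \eqref{eq:mom} and Jensen's inequality,
\[
	\tr (Z^t D) = \sum_n \lambda_n \int_\RR (1+x^2)^\kappa \ud \sigma^X_{D e_n} \gtrsim \| D \|_*^2.
\]
Let $f(u) = (1+u^2)^{2\kappa}/h(u)$. By \eqref{eq:h}, $f(u) \lesssim f(r_n) (1 + |u|/r_n)^{4\kappa+1}$ for all $u \in \RR$ and $n \geq 0$. The row $n$ and the column $n$ of $D \Lambda$ are $n$-vectors of norm $O(\lambda_n \| D e_n \|)$. Hence \eqref{eq:mom} gives
\[
	\int \frac{\ud \Pi_Z}{h(r)} = \int \frac{(1+x^2)^{2\kappa}}{h(r)} \ud \Pi_{D\Lambda} \leq \int \big( f(x) + f(y) \big) \ud \Pi_{D\Lambda} \lesssim \sum_n f(r_n) \lambda_n^2 \| D e_n \|^2 \lesssim \| D \|_*^2.
\]
By the Cauchy--Schwarz inequality, $\tr(Z^t D)^2 \leq \int h(r) \ud \Pi_D \cdot \int h(r)^{-1} \ud \Pi_Z$. So $\calB(X,Y) \gtrsim \| D \|_*^2$. Take $Y = (J_M + \tilde J_M)/2$, and add these bounds for $X = J_M$ and $X = \tilde J_M$. The terms containing $V'(Y)$ cancel. Letting $M \to \infty$ and using the convexity of $-\log$ in \eqref{eq:E}, we obtain \eqref{eq:lower}.

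For \eqref{eq:upper} take $X = J_M$ and $Y = J_M^0$. Let $\Omega_0 = [0,2)$ and $\Omega_j = [2^j, 2^{j+1})$ for $j \geq 1$. Write $D = \sum_j D_j$, where $D_j$ keeps the columns $n$ of $D$ with $r_n \in \Omega_j$. Each non-zero row or column of $D_j$ is an $n$-vector with $r_n \asymp 2^j$. Let $d_j$ be the Hilbert--Schmidt norm of $D_j$. We claim that for large $M$
\[
	\Pi_{D_j}(r \in \Omega_l) \lesssim
	\begin{cases}
		2^{-B(l-j)} d_j^2 & \text{if } l > j, \\
		2^{l-j} d_j^2 & \text{if } l \leq j.
	\end{cases}
\]
The first case follows from \eqref{eq:mom} and Chebyshev's inequality, applied to both marginals. In the second case we use only the marginal in $y$. For fixed $v$ the measures $\sigma_v^Y$ converge weakly to $\sigma_v^{J^0}$ as $M \to \infty$. For an $n$-vector $v$ and $T \geq 1$, Lemma~\ref{lem:origin} gives $\sigma_v^{J^0}([-T,T]) \lesssim T \|v\|^2/r_n$. Only finitely many rows and values $T = 2^{l+1}$ are involved, so the claim follows.

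By \eqref{eq:h}, in both cases $h(2^l) \Pi_{D_j}(r \in \Omega_l) \lesssim 2^{-A|l-j|} h(2^j) d_j^2$. The map $Z \mapsto \Pi_Z(r \in \Omega_l)^{1/2}$ is a seminorm. Thus, by Young's inequality,
\[
	\int h(r) \ud \Pi_D \lesssim \sum_l \bigg( \sum_j 2^{-A|l-j|/2} h(2^j)^{1/2} d_j \bigg)^2 \lesssim \sum_j h(2^j) d_j^2 \lesssim \| D \|_*^2.
\]
In view of \eqref{eq:BPi}, this is \eqref{eq:upper}.
\end{proof}

\subsection{The main theorem} \label{sec:4.3}
For two Jacobi matrices let
\[
	d(J, \tilde J)^2 = \sum_{n=0}^\infty (n+1) \frac{(a_n - \tilde a_n)^2 + (b_n - \tilde b_n)^2}{(a_n^0)^2},
\]
and let $\calJ$ be the set of Jacobi matrices with $d(J, J^0) < \infty$.

\begin{theorem} \label{thm:Freud}
Let $V$ be any Freud potential, and let $\mu \in \calM$ have the Jacobi matrix $J$. Then $J \in \calJ$ if and only if $\ud \mu = \ue^{\phi - V} \ud x$ for some $\phi \in \calH$. The map $J \mapsto \phi$ is a homeomorphism of $(\calJ, d)$ onto $\calH/\RR$. Moreover, for every $\mu \in \calM$,
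\begin{equation} \label{eq:sumrule}
	\lim_{N \to \infty} \calE(J^{[N]}) = \calI(\mu).
\end{equation}
\end{theorem}
\begin{proof}
Assume first that \eqref{eq:convex} holds. By Lemma~\ref{lem:size}, $d(J, \tilde J) \asymp \| J - \tilde J \|_*$. If $J \in \calJ$, then $a_n/a_n^0 \to 1$, so on a small ball around $J$ these ratios stay in a compact subset of $(0,\infty)$. In particular, $\calJ$ is an open convex subset of an affine Hilbert space, and $\calF$ is dense in it.

On $\calF$ the functional $\calE$ is non-negative by Theorem~\ref{thm:finite} and convex by \eqref{eq:lower}. By \eqref{eq:EB} and \eqref{eq:upper} it is bounded near each point of $\calJ$. A convex function that is bounded on a ball of a normed space is Lipschitz on any smaller concentric ball. Hence $\calE$ extends to a continuous convex function on $\calJ$, which still satisfies \eqref{eq:lower}. By Mazur's lemma the extension is sequentially weakly lower semicontinuous. Taking $\tilde J = J^0$ and $\rho = 1$ in \eqref{eq:lower}, and using convexity outside the unit ball, we get
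\begin{equation} \label{eq:coercive}
	\calE(J) \gtrsim \min \big( \| J - J^0 \|_*^2, \| J - J^0 \|_* \big), \quad J \in \calJ.
\end{equation}

If $J \in \calJ$, then $d(J^{[N]}, J) \to 0$. So \eqref{eq:lsc} gives $\mu \in \calS$ and $\calI(\mu) \leq \calE(J)$.

Conversely, let $\mu \in \calS$. By Theorem~\ref{thm:dense} there are $J^{(k)} \in \calF$ with $\| \phi_{J^{(k)}} - \phi_\mu \|_\calH \to 0$. Then $\calE(J^{(k)}) \to \calI(\mu)$, so the sequence $(J^{(k)})$ is bounded by \eqref{eq:coercive}. By Lemma~\ref{lem:comp}(i) it converges to $J$ entrywise. Hence $J \in \calJ$, the convergence is weak, and $\calE(J) \leq \calI(\mu)$. We have shown that $J \mapsto \mu$ is a bijection of $\calJ$ onto $\calS$, and that $\calE(J) = \calI(\mu)$.

Now let $J^{(k)}, J \in \calJ$ correspond to $\phi_k, \phi \in \calH$. If $d(J^{(k)}, J) \to 0$, then $\| \phi_k \|_\calH \to \| \phi \|_\calH$ by the continuity of $\calE$, and $\phi_k \rightharpoonup \phi$ by Lemma~\ref{lem:comp}(ii). So $\| \phi_k - \phi \|_\calH \to 0$. If instead $\| \phi_k - \phi \|_\calH \to 0$, then, as above, $\calE(J^{(k)}) \to \calE(J)$ and $J^{(k)} \to J$ weakly. By semicontinuity, $\liminf_k \calE((J^{(k)} + J)/2) \geq \calE(J)$. Now \eqref{eq:lower} gives $d(J^{(k)}, J) \to 0$. This proves the first two assertions under \eqref{eq:convex}.

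Let $V$ be an arbitrary Freud potential. For large $x_1$ the two numbers
\[
	c_\pm = V(\mp x_1) - V(\pm x_1) \pm 2 x_1 V'(\pm x_1)
\]
are positive, because $V(\pm x_1) \leq V(\pm x_0) + x_1 |V'(\pm x_1)|$. So there is a continuous $U > 0$ on $[-x_1, x_1]$ with $U(\pm x_1) = V''(\pm x_1)$ and $\int_{-x_1}^{x_1} (x_1 \pm x) U(x) \ud x = c_\pm$. We replace $V$ on $[-x_1, x_1]$ by the second primitive of $U$ that matches $V$ and $V'$ at the endpoints, and we add a normalizing constant. The result is a Freud potential $V_1$ satisfying \eqref{eq:convex}. The difference $V - V_1$ is of class $C^1$ and constant outside a compact set, so it lies in $\calH$. Thus $V$ and $V_1$ define the same class $\calS$. By the case already proved, $J^0$ belongs to the set $\calJ$ defined by $V_1$. In particular, the off-diagonal parameters of the two weights are comparable. Hence the two potentials define the same set $\calJ$ and equivalent metrics on it. This proves the first two assertions for $V$.

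Finally, if $\mu \in \calS$, then $d(J^{[N]}, J) \to 0$. Therefore $\calE(J^{[N]}) = \| \phi_{J^{[N]}} \|_\calH^2 \to \calI(\mu)$. If $\mu \notin \calS$, then \eqref{eq:sumrule} follows from \eqref{eq:lsc}.
\end{proof}

\section{Examples} \label{sec:5}

\begin{example}[Parameters of power growth] \label{ex:power}
Let $\gamma > 1$ and $\kappa_\gamma = \Gamma(\frac{\gamma}{2}) \Gamma(\frac12) / \Gamma(\frac{\gamma+1}{2})$. By \cite[Theorem 1.5]{KM}, the weight $\exp(-\kappa_\gamma |x|^\gamma)$ has $b_n^0 = 0$ and
\[
	a_n^0 = \tfrac{1}{2} (n+1)^{1/\gamma} \big( 1 + O(n^{-\min(\gamma,2)}) \big).
\]
The relative error is square summable with weight $n$. Hence Theorem~\ref{thm:Freud} gives, for every $\mu \in \calM$,
\[
	\sum_{n=0}^\infty (n+1)^{1 - 2/\gamma} \Big[ \big( a_n - \tfrac12 (n+1)^{1/\gamma} \big)^2 + b_n^2 \Big] < \infty
	\quad \Longleftrightarrow \quad
	\ud \mu = \ue^{\phi(x) - \kappa_\gamma |x|^\gamma} \ud x, \ \phi \in \calH.
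\]
All these Jacobi matrices have purely absolutely continuous spectrum equal to $\RR$. The condition involves only the size of the perturbation and not its differences. The density need not be continuous, since a function in $\calH$ can be unbounded from above and below on every interval.
\end{example}

\begin{example}[Rational modifications of the Gaussian measure]
Let $s, u > 0$, and let $\mu$ have density proportional to $\frac{x^2 + s^2}{x^2 + u^2} \ue^{-x^2/2}$. The Fourier transform of $\log \frac{x^2+s^2}{x^2+u^2}$ is $2 \pi (\ue^{-u|t|} - \ue^{-s|t|})/|t|$. So Theorem~\ref{thm:Hermite} gives
\[
	\sum_{n=0}^\infty (n+1) \, G \Big( \frac{a_n^2}{n+1} \Big) = \int_0^\infty \big( \ue^{-ut} - \ue^{-st} \big)^2 \frac{\ud t}{t} = \log \frac{(s+u)^2}{4su}.
\]
\end{example}

\begin{example}[Beyond the Hilbert--Schmidt class]
Let $b_n = 0$, and let $a_n^2$ equal $n+1$ for even $n$ and $n+3$ for odd $n$. Then $a_n - \sqrt{n+1} = O(n^{-1/2})$. So $J$ differs from the Hermite matrix by an operator that lies in every Schatten class of index greater than $2$. However, $p_{2k+1}(0) = 0$ and
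\[
	p_{2k}^2(0) = \prod_{j<k} \frac{2j+1}{2j+4} = O(k^{-3/2}),
\]
so $\mu$ has an atom at $0$. Thus the absolute continuity in Theorem~\ref{thm:Hermite} fails for every larger Schatten class.
\end{example}

\begin{example}[Meixner--Pollaczek polynomials]
The weight $w^0(x) = 1/(2 \cosh(\pi x/2))$ has $a_n^0 = n+1$ and $b_n^0 = 0$. Its potential grows linearly, so Theorem~\ref{thm:Freud} does not apply. Still, the potential is admissible and convex. For any such potential $\calB \geq 0$ by \eqref{eq:Klein}. Hence \eqref{eq:EB}, Theorem~\ref{thm:dense} and Fatou's lemma give the one-sided bound
\[
	2 \sum_{n=0}^\infty (n+1) \, G \Big( \frac{a_n}{a_n^0} \Big) \leq \| \log g \|_\calH^2
\]
for every probability measure $g \ud \mu^0$ with $\log g \in \calH$. We do not have a necessary and sufficient condition in this case.
\end{example}

\end{document}
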